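\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{\mathcal{O}_s}

\begin{document}

\title{On Arnold's Problem for Symmetric Twin Peaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimise the Dirichlet integral among symmetric area-preserving deformations of a Morse function on the disc with two equal peaks and a saddle. For every such function we construct a minimiser in the strong closure of this class, and show that it has a singularity of type $|x|$ along a segment. This proves, in the symmetric class, the conjectured collapse of the saddle into a current sheet. The main tool is a maximum principle built from the rotation invariance of the disc.
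\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $u_0$ be a smooth function on the unit disc $D$ that vanishes on $\partial D$. Arnold's problem \cite{Ar,AK} is to minimise
\[
E(v)=\frac12\int_D|\nabla v|^2
\]
over the orbit $\mathcal O$ of all functions $u_0\circ\phi$, where $\phi$ is an area-preserving diffeomorphism of $\overline D$. If $\nabla^\perp u_0$ is a magnetic field frozen into an incompressible fluid, then $\mathcal O$ describes the fields that the fluid can reach, and a minimiser is a fully relaxed state. It is also the stream function of a steady Euler flow.

When $u_0$ has a single critical point, the minimiser is its radial rearrangement \cite{AK}; see also \cite{Hao}. The next case is a mountain with two peaks and a saddle. Here the conjecture recorded by Arnold is that the infimum is reached at a function with a singularity of type $|x|$ along a curve, which takes the place of the saddle. In Moffatt's theory of magnetic relaxation \cite{Mof}, this is the collapse of an X-point into a current sheet.

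The evidence for this picture has been numerical and heuristic \cite{Lin,Gru}. On the rigorous side, Laurence and Stredulinsky \cite{LS1,LS2} studied weak minimisers with prescribed distribution or topology, and the relaxation dynamics is analysed in \cite{Bre,BFV}. Symmetry theorems for elliptic equations and steady flows \cite{GNN,WZ,EHSX} obstruct regular equilibria with two peaks in a disc, but they do not describe the singularity that appears instead. We know of no earlier proof, for any Morse function $u_0$, that minimisation opens the saddle into a singular curve.

The difficulty is that there is one area constraint for each level. Formally a minimiser solves $-\Delta u=P'(u)$, where the multiplier $P$ is an unknown function with no a priori regularity. Moreover, the area between neighbouring level curves has a logarithmic singularity at the height of the saddle, which is exactly where we need to control $P$.

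In this work we prove the conjecture in the symmetric setting. Throughout we make the following \emph{twin peak assumption}:
\begin{quote}
(TP) The function $u_0\in C^\infty(\overline D)$ is even in $x$ and positive in $D$, with $u_0=0$ and $\nabla u_0\ne0$ on $\partial D$. It has exactly three critical points, all non-degenerate: a saddle of height $c$, and two maxima of height $m$ that lie off the $y$-axis.
\end{quote}
Let $\Os$ be the set of $v\in\mathcal O$ that are invariant under some isometry of $D$ exchanging their two maxima. This is the natural class for the relaxation of a symmetric field, since the equations of motion preserve the symmetry. Its elements are smooth and have a non-degenerate saddle. We make no smallness assumption, and no assumption on the shape of the level sets.

\begin{thm}\label{T1}
Under (TP), there are a function $u\in H^1_0(D)\cap C(\overline D)$, even in $x$ and in $y$, and a sequence in $\Os$ converging to $u$ uniformly and in $H^1$, such that
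\[
E(u)=\inf_{\Os}E .
\]
\end{thm}

The next two theorems concern the minimiser that we construct. It is a limit of solutions to semilinear thin obstacle problems, in which the obstacle keeps the two peaks apart. For these solutions we bound the length of the level curves and bound the pressure from above. Together with an exact formula for $P$, this gives

\begin{thm}\label{T2}
There is $t_1>c$ such that $\nabla u$ is bounded in $\{u<t_1\}$.
\end{thm}

It remains to show that the two peaks really press against each other. For this we use the quotient $N=\partial_\vartheta u/\partial_yu$, where $\vartheta$ is the polar angle. It solves an elliptic equation in divergence form. The conjugate function of $N$ is controlled, through the maximum principle, by the variation of the pressure along the contact set. If the contact set were a point, or if the slope of $u$ vanished along it, the level curves would be circular arcs, and this turns out to be impossible. The outcome is our main result.

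\begin{thm}\label{T3}
There are $\ell_0>0$ and a continuous, even, strictly positive function $\sigma$ on $(-\ell_0,\ell_0)$, non-increasing in $|y|$, such that
\[
u(x,y)=c+\sigma(y)|x|+o(|x|)\qquad\text{as }x\to0,
\]
locally uniformly for $|y|<\ell_0$.
\end{thm}

Thus $\nabla^\perp u$ reverses direction across a segment, with a jump of size $2\sigma$. Two questions are not settled here. We do not know whether the minimiser is unique, and we do not know whether $\inf_{\mathcal O}E=\inf_{\Os}E$. In particular, our results do not cover the conjecture without the symmetry constraint.

Several of our tools are known. The pressure is the $P$-function used by Modica \cite{Mod}. The equation for the direction of the gradient appears in work of Farina \cite{Far} and Hamel--Nadirashvili \cite{HN}, and the associated energy is studied in \cite{GXX,GLXX}. Quotients of solutions to the linearised equation were used by Berestycki, Caffarelli and Nirenberg \cite{BCN}. Our formula for $P$ is a weak form of Grad's equation \cite{GHS,LS1}.

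The paper has four further sections. Section 2 constructs $u$ as the minimiser of a relaxed problem. Theorems \ref{T2} and \ref{T3} are proved in Sections 3 and 4. In Section 5 we approximate $u$ by elements of $\Os$, which proves Theorem \ref{T1}.

\section{Approximation by thin obstacle problems}

We write $z=(x,y)=re^{i\vartheta}$ and
\[
D^+=D\cap\{x>0\},\qquad Q=D^+\cap\{y>0\},\qquad I=D\cap\{x=0\}.
\]
Let $A(t)=|\{u_0>t\}|$, $\rho=-A'$ and $g=1/\rho$. By the Morse lemma, $\rho$ is smooth and positive on $[0,c)\cup(c,m]$. Near $c$ it is comparable to $|\log|t-c||$, and $|\rho'|\le C/|t-c|$. Hence
\begin{equation}\label{g}
g\in W^{1,1}(0,m),\qquad g(c)=0,\qquad \rho\in L^p(0,m)\ \text{ for all }p<\infty .
\end{equation}

\begin{defi}
Let $\mathcal K$ be the set of $v\in H_0^1(D)$ that are even in $x$ and satisfy $v\le c$ on $I$. Let $\mathcal A$ be the set of $v\in\mathcal K$ that are equimeasurable with $u_0$, and put $E_0=\inf_{\mathcal A}E$.
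\end{defi}

Every level set of a function in $\mathcal A$ has measure zero.

We use two rearrangements of a continuous function $0\le v\in H^1_0(D)$. The first is Steiner symmetrisation in $y$. The second applies when $v(-z)=v(z)$: write $v(z)=\tilde v(z^2)$ and replace $\tilde v$ by its circular symmetrisation about the positive real axis. The result is even in $x$ and $y$, and on each circle $|z|=r$ it is non-increasing for $0\le\vartheta\le\pi/2$. Both rearrangements preserve the distribution function and do not increase $E$. Both strictly decrease $\int y^2v$ unless they leave $v$ unchanged. See \cite{Bae}; for the second we also use the conformal invariance of $E$.

\begin{lem}\label{lower}
$\inf_{\Os}E\ge E_0$.
\end{lem}

\begin{proof}
Let $v\in\Os$. Its symmetry is a reflection or the rotation by $\pi$, and it exchanges the two components of $\{v>c\}$. In the first case the axis cannot meet $\{v>c\}$, so a rotation of $v$ lies in $\mathcal A$. In the second case no circle $|z|=r$ is contained in $\{v>c\}$, so the second rearrangement of $v$ lies in $\mathcal A$.
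\end{proof}

Fix a sequence $\chi_j\in C_c^\infty(0,\infty)$ that is dense in $C_0(0,\infty)$. Among the minimisers in $\mathcal K$ of
\[
E(v)+k\sum_{j\le k}\Big(\int_D\chi_j(v)-\int_D\chi_j(u_0)\Big)^2,
\]
which form a non-empty compact subset of $L^2$, choose $u_k$ with the least value of $\int y^2u_k$. The minimum of the functional is at most $E_0$. So every weak limit of $u_k$ belongs to $\mathcal A$, and along a subsequence
\begin{equation}\label{conv}
u_k\to u\ \text{ strongly in }H^1,\qquad u\in\mathcal A,\qquad E(u)=E_0 .
\end{equation}
This is the function $u$ of our theorems. We always take $k$ large, we pass to further subsequences freely, and constants $C$ do not depend on $k$.

Comparison with its positive part gives $u_k\ge0$. The Euler--Lagrange conditions are
\[
-\Delta u_k=f_k(u_k)\ \text{ in }D^+,\qquad u_k\le c,\quad \partial_xu_k\ge0,\quad (c-u_k)\partial_xu_k=0\ \text{ on }I,
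\]
for some $f_k\in C_c^\infty(0,\infty)$. Derivatives on $I$ are always taken from the right. Solutions of this Signorini problem are $C^{1,\alpha}$ up to $I$ \cite{Caf}, and $u_k$ is smooth in $\overline D$ away from the compact contact set $S_k=I\cap\{u_k=c\}$. Since $f_k(0)=0$, we have $u_k>0$ in $D$ and $\partial_ru_k<0$ on $\partial D$.

\begin{lem}\label{mono}
The function $u_k$ is even in $y$, and $S_k=\{0\}\times[-\ell_k,\ell_k]$ with $\ell_k>0$. Moreover:
\begin{enumerate}
\item $\partial_\vartheta u_k\le0$ in $Q$;
\item $\partial_yu_k<0$ in $(\overline D\cap\{y>0\})\setminus S_k$, and $\partial_{yy}u_k(x,0)<0$ for $0<x<1$;
\item $\partial_xu_k(0,\cdot)$ is strictly decreasing on $[0,\ell_k]$ and vanishes at $\ell_k$.
\end{enumerate}
\end{lem}

\begin{proof}
By the choice of $u_k$, it is unchanged by the first rearrangement, and then also by the second. This gives the evenness, (1), and $\partial_yu_k\le0$ for $y>0$. If $S_k$ had at most one point, $u_k$ would solve the equation in all of $D$. It would then be radially decreasing \cite{GNN}, so $u_k\le c$, against \eqref{conv}. The function $\partial_yu_k$ solves the linearised equation, and it vanishes on $\{y=0\}$ and on $S_k$. The strong maximum principle and Hopf's lemma give (2) and (3).
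\end{proof}

We split the part of $\partial Q$ where $y>0$, apart from the point $(0,\ell_k)$, into
\[
\Gamma_1=\{0\}\times(0,\ell_k),\qquad \Gamma_2=(\partial Q\cap\{y>0\})\setminus S_k .
\]

\begin{lem}\label{mp}
Let $V\in C(\overline Q)$ solve $\Delta V+f_k'(u_k)V=0$ in $Q$, with $V\not\equiv0$ on $\partial Q$. Then every component $G$ of $Q\cap\{V\neq0\}$ has a boundary point on $\partial Q$ at which $V\ne0$.
\end{lem}

\begin{proof}
The form $\int_Q|\nabla\varphi|^2-f_k'(u_k)\varphi^2$ is non-negative on $H^1_0(Q)$, because $-\partial_yu_k$ is a positive solution. Suppose that $V=0$ on $\partial G$. Testing with $(|V|-\eps)_+1_G$ shows that $|V|1_G$ lies in $H^1_0(Q)$ and makes the form vanish. It is therefore a non-negative solution in $Q$. So $G=Q$ and $V=0$ on $\partial Q$, a contradiction.
\end{proof}

The relaxed problem does not limit the number of peaks. We now show that no new ones appear. By Lemma \ref{mono}, the function
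\begin{equation}\label{N}
N_k=\frac{\partial_\vartheta u_k}{\partial_yu_k}=x-y\,\frac{\partial_xu_k}{\partial_yu_k}
\end{equation}
is smooth and non-negative in $D^+$.

\begin{prop}\label{peak}
There is $a_k\in(0,1)$ such that $\partial_xu_k(x,0)$ is positive for $0\le x<a_k$ and negative for $a_k<x\le1$. So the only critical points of $u_k$ in $\overline Q$ are $(a_k,0)$ and $(0,\ell_k)$.
\end{prop}

\begin{proof}
For $\lambda>0$ let
\[
V=(N_k-\lambda)\partial_yu_k=(x-\lambda)\partial_yu_k-y\,\partial_xu_k .
\]
This function solves the linearised equation. It is negative on $\Gamma_1$, positive on $\Gamma_2$, and zero on the rest of $\partial Q$. By Lemma \ref{mp}, each component of $\{N_k>\lambda\}$ in $Q$ reaches $\Gamma_1$, and each component of $\{N_k<\lambda\}$ reaches $\Gamma_2$.

Suppose that $x_1<x_2$ and $N_k(x_1,0)<\lambda<N_k(x_2,0)$. We obtain disjoint paths in $Q$ from $(x_2,0)$ to $\Gamma_1$ and from $(x_1,0)$ to $\Gamma_2$. This is impossible, because their ends alternate along $\partial Q$. Hence $N_k(\cdot,0)$ is non-increasing.

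On $\{y=0\}$ we have $\partial_xu_k=(x-N_k)\partial_{yy}u_k$, so $\partial_xu_k(\cdot,0)$ vanishes at most once. It is positive at $0$ and negative at $1$.
\end{proof}

Define $b_k\in(a_k,1)$ by $u_k(b_k,0)=c$.

\begin{lem}\label{planes}
Let $e=(e_1,e_2)$ be a unit vector with $e_1>0$ and $|e_2|\le1/4$. Then $\partial_eu_k\le0$ in $D\cap\{z\cdot e\ge2b_k/3\}$. In particular $a_k\le2b_k/3$.
\end{lem}

\begin{proof}
By Lemma \ref{mono}(1), $u_k<c$ for $|z|>b_k$. Hence $|z\cdot e|\le b_k/4$ on $S_k$. Let $\lambda\ge2b_k/3$, and let $z^\lambda$ be the reflection of $z$ in the line $\{z\cdot e=\lambda\}$. The cap $D\cap\{z\cdot e>\lambda\}$ does not meet $S_k$. If $z^\lambda\in S_k$, then $z\cdot e\ge13b_k/12$, and so $u_k(z^\lambda)-u_k(z)>0$. Thus $u_k(z^\lambda)-u_k(z)$ solves a linear equation with bounded potential near every point of the cap where it is non-positive. This is all that the method of moving planes \cite{BN} requires, so the difference is non-negative for all these $\lambda$.
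\end{proof}

We may assume that $a_k\to a$, $b_k\to b$ and $\ell_k\to\ell$. At this stage $\ell$ could be zero.

\begin{cor}\label{unif}
The function $u$ is continuous, and $\min(u_k,m')\to\min(u,m')$ uniformly for each $m'<m$. We have $u=c$ on $\{0\}\times[-\ell,\ell]$, $u(a,0)=m$, $\ell<1$ and $0<a\le 2b/3$. The function $u(\cdot,0)$ is non-decreasing on $[0,a]$ and non-increasing on $[a,1]$.
\end{cor}

\begin{proof}
Extend $u_k$ by zero. By Proposition \ref{peak}, each component of $\{u_k>t\}$ with $t<m'$ has area at least $A(m')/4$. Also, from every point there is a vertical ray along which $u_k$ does not increase. So on discs of radius less than some $r_0$, the function $\min(u_k,m')$ takes its extrema on the boundary. By the Courant--Lebesgue lemma its oscillation on discs of radius $r$ is at most $C(\log(r_0/r))^{-1/2}$. This gives the uniform convergence, and the other claims follow from it.
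\end{proof}

\section{Pressure estimates and Lipschitz regularity}

In this section we prove Theorem \ref{T2}. Let $F_k$ be a primitive of $f_k$. Define the pressure $\Pi_k$, and the angle $\theta_k\in[-\pi,0]$ on $\overline Q$, by
\[
\Pi_k=\tfrac12|\nabla u_k|^2+F_k(u_k),\qquad \nabla u_k=|\nabla u_k|(\cos\theta_k,\sin\theta_k).
\]
Both are smooth in $\overline Q$ away from the two critical points. From $\nabla\Pi_k=D^2u_k\nabla u_k-\Delta u_k\nabla u_k$ we get
\begin{equation}\label{CR}
|\nabla u_k|^2\nabla\theta_k=\partial_xu_k\nabla\partial_yu_k-\partial_yu_k\nabla\partial_xu_k=(\partial_y\Pi_k,-\partial_x\Pi_k).
\end{equation}
Away from the critical points we also have
\begin{equation}\label{Pieq}
\dv\big(|\nabla u_k|^{-2}\nabla\Pi_k\big)=0\ \text{ in }D^+,\quad \partial_x\Pi_k=0\ \text{ on }I,\quad \partial_r\Pi_k=-|\nabla u_k|^2\ \text{ on }\partial D .
\end{equation}
Let $d_k$ be the distance to $\{(a_k,0),(0,\ell_k)\}$.

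\begin{lem}\label{cacc}
Let $0\le\eta\le1$ be smooth and vanish near $\partial D$ and near $\{d_k=0\}$. Then
\begin{align}
\int_Q\eta^2|\nabla u_k|^2|\nabla\theta_k|^2&\le C\int_Q|\nabla u_k|^2\big(|\nabla\eta|^2+\eta^2d_k^{-2}\big),\label{c1}\\
\int_Q\eta^2|\nabla u_k|^2|\nabla\theta_k|^2&\le C\int_Q\big(|\nabla u_k|^2|\nabla\eta|^2+|\Pi_k|\,|\nabla\eta|\,d_k^{-1}\big).\label{c2}
\end{align}
\end{lem}

\begin{proof}
On $\{y=0\}$ the angle $\theta_k$ is $0$ for $x<a_k$ and $-\pi$ for $x>a_k$. On $I$ it is $0$ for $y<\ell_k$ and $-\pi/2$ for $y>\ell_k$. The bounded function
\[
\theta^*=\arg(a_k^2-z^2)-\tfrac12\arg(z^2+\ell_k^2)
\]
has the same values on these two sides, and $|\nabla\theta^*|\le3/d_k$ in $Q$. The field in \eqref{CR} is divergence free. Testing with $\eta^2(\theta_k-\theta^*)$ gives
\[
\int_Q\eta^2|\nabla u_k|^2|\nabla\theta_k|^2\le C\int_Q|\nabla u_k|^2|\nabla\eta|^2+2\Big|\int_Q\eta^2|\nabla u_k|^2\nabla\theta_k\cdot\nabla\theta^*\Big| .
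\]
Young's inequality gives \eqref{c1}. For \eqref{c2}, insert \eqref{CR} in the last integral and integrate by parts. There is no boundary term, since $\theta^*$ is locally constant along the two sides.
\end{proof}

Let $Q^*=(\overline Q\cap D)\setminus\{(a,0),(0,\ell)\}$. By \eqref{c1}, $|\nabla u_k||\nabla\theta_k|$ is bounded in $L^2$ on compact subsets of $Q^*$. Since $\nabla u_k$ converges in $L^2$, the functions $|\nabla\Pi_k|=|\nabla u_k|^2|\nabla\theta_k|$ are equi-integrable there. After choosing the additive constants in $F_k$, we may assume that
\begin{equation}\label{Piconv}
\Pi_k\to\Pi\quad\text{weakly in }W^{1,1}_{loc}(Q^*)\text{ and strongly in }L^1_{loc}(Q^*).
\end{equation}

Next we bound the length of the level curves.

\begin{lem}\label{length}
There is $t_1\in(c,m)$ such that, for all measurable $\chi\ge0$ vanishing outside $(0,t_1)$,
\[
\int_D\chi(u)|\nabla u|\le C\int\chi(t)\,dt .
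\]
\end{lem}

\begin{proof}
Each level set of $u_k$ in $Q$ is a graph over an interval. Its slope is $p_k=-\partial_xu_k/\partial_yu_k$, and $N_k\ge0$ says that
\begin{equation}\label{slope}
p_k\ge-x/y .
\end{equation}
Fix $0<\xi_1<\xi_2<a$ with $c<u(\xi_1,0)<u(\xi_2,0)<m$.

\textit{Claim: there is $\Lambda$ such that $p_k\ge-\Lambda$ in $Q\cap\{x<\xi_1\}$ for large $k$.}
Put $2\delta=u(\xi_2,0)-u(\xi_1,0)$ and $\mathcal R=[\xi_1,\xi_2]\times[0,1/\Lambda]$. For large $\Lambda$ and $k$, the rectangle $\mathcal R$ lies in a fixed compact subset of $Q^*$, and the values of $u_k$ on its right side exceed those on its left side by at least $\delta$.

Suppose that $V=\partial_xu_k-\Lambda\partial_yu_k$ is negative at a point of $Q$ with $x<\xi_1$. By \eqref{slope}, the set $\{V<0\}$ lies in $\{y<1/\Lambda\}$. Also $V\ge0$ on $I\cap\overline Q$ and on $[0,a_k]\times\{0\}$. So Lemma \ref{mp} gives a path in $\{V<0\}$ that crosses $\mathcal R$ from left to right. On this path $\theta_k<-\pi/2$, while $\theta_k=0$ on the bottom of $\mathcal R$. Hence, for almost every $\alpha\in(-\pi/2,0)$, the set $\{\theta_k=\alpha\}$ contains an arc in $\mathcal R$ joining the two vertical sides. By the coarea formula and \eqref{c1},
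\[
\frac{\pi\delta}2\le\int_{\mathcal R}|\nabla u_k||\nabla\theta_k|\le C\Lambda^{-1/2}.
\]
This fails for large $\Lambda$, which proves the claim.

By Lemma \ref{planes}, $u\ge c$ on the sector of points $(b,0)-se$, where $0\le s\le b/4$ and $e$ is as in that lemma. Since $\{u=c\}$ is a null set, $u>c$ at some point with $x\ge3b/4$. It follows that $u(3b/4,0)>c$. So there are $t_1\in(c,m)$ and $h_0>0$ such that, for large $k$,
\[
u_k>t_1\quad\text{on }[\xi_1,3b/4]\times[0,h_0].
\]
Consider the graph $Q\cap\{u_k=t\}$ with $t<t_1$. Its slope is at least $-\Lambda$ for $x<\xi_1$. It is at least $-1/h_0$ for $\xi_1\le x\le3b/4$, by \eqref{slope}. It is at most $0$ for $x>3b/4$, by Lemma \ref{planes}. The length of the graph is therefore bounded. We conclude with the coarea formula and \eqref{conv}.
\end{proof}

\begin{lem}\label{upper}
$\Pi\le C$ almost everywhere in $Q\cap\{u<t_1\}$.
\end{lem}

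\begin{proof}
Choose $r_0$ such that $u>t_1$ on the closed disc $\overline{B_{2r_0}(a,0)}$. By \eqref{Piconv} there are $r_k\in(r_0,2r_0)$ with $|\Pi_k|\le C$ on $\partial B_{r_k}(a,0)$. Consider the maximum of $\Pi_k$ over $\overline{D^+}\setminus B_{r_k}(a,0)$. It is not attained at $(0,\pm\ell_k)$, where $\Pi_k=F_k(c)<\Pi_k(0)$. By \eqref{Pieq}, the strong maximum principle and Hopf's lemma, it is attained on $\partial B_{r_k}(a,0)$.
\end{proof}

We now use the exact area constraint. Define $K\in L^1(0,m)$ by requiring
\[
\int_D\chi(u)|\nabla u|^2=\int\chi K\,dt\qquad\text{for all bounded }\chi .
\]

\begin{lem}\label{bern}
Let $J=(0,c)$ and $t_0=0$, or let $J=(c,t_1)$ and $t_0=t_1$. Then, almost everywhere in $G=Q\cap\{u\in J\}$,
\[
\Pi=\tfrac12|\nabla u|^2+P(u),\qquad\text{where}\quad P(t)=C_J-g(t)K(t)+\int_{t_0}^tg'K
\]
and $C_J$ is a constant.
\end{lem}

\begin{proof}
Take $X\in C_c^\infty(G;\mathbb R^2)$, extend it to $D$ by reflection in both axes, and let $\Phi_s=\mathrm{id}+sX$. The distribution function of $u\circ\Phi_s^{-1}$ is
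\[
A_s(t)=A(t)+s\,q(t)+s^2\int_{\{u>t\}}\det DX,\qquad q(t)=\int_{\{u>t\}}\dv X .
\]
Both integrals are Lipschitz functions of $t$ with compact support in $J$. Hence $\psi_s=A^{-1}\circ A_s$ is the identity outside a compact subset of $J$, and $\psi_s(t)=t-s\,gq+O(s^2)$ in $W^{1,\infty}$. The function $\psi_s\circ u\circ\Phi_s^{-1}$ belongs to $\mathcal A$. Differentiating its energy at $s=0$ gives
\[
\int_D\Big(\tfrac12|\nabla u|^2\dv X-\nabla u\cdot DX\,\nabla u\Big)=\int(gq)'K=-\int Pq'=\int_DP(u)\dv X .
\]
For $u_k$, the integral on the left equals $\int_D F_k(u_k)\dv X$, by the equation. Letting $k\to\infty$ and comparing, we find that $\Pi-\frac12|\nabla u|^2-P(u)$ has zero gradient in $G$. The open set $G$ is connected, since its vertical sections and its projection to the $x$-axis are intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
On either interval $J$ put $H(t)=\big|\int_{t_0}^t|g'|K\big|$, which is finite. Lemmas \ref{upper} and \ref{bern} give
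\begin{equation}\label{grad}
|\nabla u|^2\le C\big(1+K(u)+H(u)\big)\qquad\text{in }\{u\in J\}.
\end{equation}
Lemma \ref{length} then yields $K\le C(1+K+H)^{1/2}$ almost everywhere in $J$, and so $K\le C(1+H)$. Since $g'$ is integrable, Gronwall's inequality shows that $H$ and $K$ are bounded on $J$. Now \eqref{grad} gives the result.
\end{proof}

In view of \eqref{g}, the proof also gives

\begin{cor}\label{Plim}
The functions $K$ and $P$ are bounded on $(0,t_1)$, and $\Pi$ is bounded in $Q\cap\{u<t_1\}$. Moreover, $P(t)$ has an essential limit $P_*$ as $t\downarrow c$.
\end{cor}

\section{The singular segment}

In this section we prove Theorem \ref{T3}. The bounds just obtained hold for $u$, but we do not have them for $u_k$. The following lemma is a sufficient substitute.

\begin{lem}\label{circle}
Let $z_0=(0,y_0)$ with $0\le y_0\le\ell$, and let $\eps>0$. There is $r>0$ such that, for every large $k$, some $s_k\in(r,\eps)$ satisfies
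\[
\int_{Q\cap\partial B_{s_k}(z_0)}\big(|\nabla\Pi_k|+|\nabla u_k|^2\big)\le\eps .
\]
\end{lem}

\begin{proof}
All discs are centred at $z_0$. Fix $R<\eps$ so small that $B_{4R}\subset D\cap\{u<t_1\}$, and that $(0,\ell)\notin B_{4R}$ if $y_0<\ell$. For $r<R$, take $\eta$ supported in $B_{2R}\setminus B_{r/2}$, equal to $1$ on $B_R\setminus B_r$, and with $|\nabla\eta|\le C/|z-z_0|$. For large $k$ we have $d_k\ge|z-z_0|/2$ on its support. Since $\nabla u$ and $\Pi$ are bounded there, \eqref{c2} gives
\[
\limsup_{k\to\infty}\int_{Q\cap B_R\setminus B_r}|\nabla u_k|^2|\nabla\theta_k|^2\le C,
\]
with $C$ independent of $r$. By \eqref{CR} and the Cauchy--Schwarz inequality,
\[
\limsup_{k\to\infty}\int_r^R\frac{ds}s\int_{Q\cap\partial B_s}\big(|\nabla\Pi_k|+|\nabla u_k|^2\big)\le C+C\sqrt{\log(R/r)} .
\]
The right-hand side is less than $\eps\log(R/r)$ when $r$ is small.
\end{proof}

\begin{lem}\label{expansion}
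Suppose that $\ell>0$. There is a continuous, even function $\sigma\ge0$ on $(-\ell,\ell)$, non-increasing in $|y|$, such that
\[
\lim_{k\to\infty}\Pi_k(0,y)=P_*+\tfrac12\sigma(y)^2,\qquad \lim_{x\to0}\frac{u(x,y)-c}{|x|}=\sigma(y).
\]
The second limit is locally uniform.
\end{lem}

\begin{proof}
Let $z_0=(0,y_0)$ with $0\le y_0<\ell$, and let $\eps$ be small. Lemma \ref{circle} and the maximum principle for \eqref{Pieq} show that, for large $k$, the oscillation of $\Pi_k$ in $D^+\cap B_r(z_0)$ is at most $\eps$. With \eqref{Piconv}, this implies that $\Pi_k(z_0)$ converges, and that its limit is the essential limit of $\Pi$ at $z_0$. This limit is continuous in $y_0$. It is non-increasing in $y_0$ by Lemma \ref{mono}(3).

By Lemma \ref{mono}(1) we have $u\ge c$ in $B_\ell(0)$, and so $u>c$ almost everywhere there. Lemma \ref{bern} and Corollary \ref{Plim} now show that $|\nabla u|$ has an essential limit $\sigma(y_0)$ at $z_0$, and that the first formula holds.

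Let $0<y_1<y_2<\ell$. For small $x>0$, Theorem \ref{T2} and the two monotonicity properties give
\[
\int_{y_1}^{y_2}|\partial_yu|\,dy=u(x,y_1)-u(x,y_2)\le Cx,\qquad \partial_xu\ge\frac xy\,\partial_yu\ge-Cx .
\]
Thus $\int_{y_1}^{y_2}(|\nabla u|-\partial_xu)\,dy\le Cx$, and $(u(x,\cdot)-c)/x\to\sigma$ in $L^1(y_1,y_2)$. These functions are monotone in $y$ and $\sigma$ is continuous, so the convergence is locally uniform in $(0,\ell)$. Near $y=0$, the lower bound follows from monotonicity, and the upper bound from the limit of $|\nabla u|$ at the origin.
\end{proof}

We still have to show that $\ell>0$ and $\sigma(0)>0$. By \eqref{CR} and the equation for $u_k$, there are functions $Z_k$ and $W_k$ on $Q$ with
\begin{equation}\label{ZW}
\nabla Z_k=y\nabla\Pi_k+\partial_yu_k\nabla u_k,\qquad \nabla W_k=x\nabla\Pi_k+\partial_xu_k\nabla u_k .
\end{equation}
They are smooth in $\overline Q\setminus\{(0,\ell_k)\}$. We can normalise them so that $Z_k=0$ on $\{y=0\}$ and $W_k=0$ on $\{0\}\times(\ell_k,1)$, because the tangential derivatives vanish there. Differentiating \eqref{N} and using \eqref{CR}, we see that $Z_k$ is conjugate to $N_k$:
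\begin{equation}\label{conj}
(\partial_yu_k)^2\nabla N_k=(\partial_yZ_k,-\partial_xZ_k).
\end{equation}

\begin{lem}\label{vanish}
Suppose that $\ell=0$, or that $\ell>0$ and $\sigma$ is constant. Then $Z_k\to0$ locally uniformly in $Q$.
\end{lem}

\begin{proof}
Apply Lemma \ref{circle} at $z_0=(0,\ell)$ with a small $\eps$, and let $\Omega=Q\setminus\overline{B_{s_k}(z_0)}$. By \eqref{ZW}, the oscillation of $Z_k$ on the arc $Q\cap\partial B_{s_k}(z_0)$ is at most $\eps$. If $\ell=0$, this arc ends on $\{y=0\}$, where $Z_k=0$. If $\ell>0$, it ends on $\Gamma_1$. There $\partial_yZ_k=y\,\partial_y\Pi_k\le0$, so for $0\le y\le\ell-r$ we have
\[
|Z_k(0,y)|\le\Pi_k(0,0)-\Pi_k(0,\ell-r),
\]
and this tends to $0$ by Lemma \ref{expansion}. In both cases $|Z_k|\le2\eps$ on $\partial\Omega\setminus\Gamma_2$ for large $k$.

By \eqref{conj}, $\dv((\partial_yu_k)^{-2}\nabla Z_k)=0$ in $Q$. On $\Gamma_2$ we have $\partial_yu_k<0$ and $N_k=0$, so the normal derivative of $Z_k$ vanishes there. The strong maximum principle and Hopf's lemma give $|Z_k|\le2\eps$ in $\Omega$. At the corner $(0,1)$, Hopf's lemma is applied after even reflection in $x$.
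\end{proof}

\begin{lem}\label{rigid}
The functions $Z_k$ do not converge to $0$ locally uniformly in $Q$.
\end{lem}

\begin{proof}
Suppose that they do. By \eqref{Piconv} and \eqref{ZW}, the functions $W_k$ converge weakly in $W^{1,1}_{loc}(Q^*)$ to some $W$ with $W=0$ on $\{0\}\times(\ell,1)$, and
\begin{equation}\label{par}
\nabla\Pi=-\frac{\partial_yu}y\,\nabla u,\qquad \nabla W=\Big(\partial_xu-\frac xy\,\partial_yu\Big)\nabla u .
\end{equation}
We work in the part of $\overline Q$ where $y>0$ and $0<u<t_1$. There $\Pi$ and $W$ are locally Lipschitz, by Theorem \ref{T2}.

Let $h(x,t)=\sup\{y:u(x,y)>t\}$, which is defined on the interval $I_t=\{x>0:u(x,0)>t\}$. We use the following observation. Suppose that $V\chi(u)\nabla u$ is curl free for every $\chi\in C_c(0,t_1)$. Then
\[
-\int V\chi(u)\,\partial_yu\,dy=\int V(x,h(x,t))\chi(t)\,dt
\]
does not depend on $x$, as long as $u(x,0)>\max\operatorname{supp}\chi$. So, for almost every $t$, the function $V(x,h(x,t))$ is almost everywhere constant on $I_t$.

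By \eqref{par} this applies to $V=\Pi$ and to $V=W$. Both also satisfy $|\partial_yV|\le C|\partial_yu|$ locally. Hence they are locally Lipschitz functions of $u$. Call the derivatives of these functions $\alpha$ and $\beta$. Then \eqref{par} becomes
\begin{equation}\label{circ}
\nabla u=\big(\beta(u)-\alpha(u)x,\,-\alpha(u)y\big)\qquad\text{a.e. in }\{\nabla u\ne0\}.
\end{equation}
On almost every vertical line, almost every value of $u$ is taken at a point where $\partial_yu<0$. Thus $\alpha>0$ almost everywhere in $(0,t_1)$.

On $\{0\}\times(\ell,1)$ the function $u$ takes every value in $(0,c)$, and $W=0$. So $\beta=0$ on $(0,c)$, and $\min(u,c)$ is radial by \eqref{circ}. Therefore $\{u>c\}$ is a disc $B_R(0)$, up to a null set.

By \eqref{circ}, the observation also applies to $V=\frac12\alpha(u)|z|^2-\beta(u)x$. It shows that, for almost every $t$, the function $x^2+h(x,t)^2$ agrees almost everywhere on $I_t$ with an affine function of $x$. As $t\downarrow c$ we have $h(x,t)\uparrow\sqrt{R^2-x^2}$ for almost every $x\in(0,R)$. So these affine functions converge uniformly on $[0,1]$ to the constant $R^2$. For almost every $t>c$ close to $c$, we conclude that $h(x,t)\ge R/2$ for almost every $x\in I_t\cap(0,R/2)$.

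Since $u(x,0)\to c$ as $x\to0$, this means that $u(x,y)=u(x,0)$ in some rectangle $(0,\delta)\times(0,R/2)$. As $\alpha>0$, \eqref{circ} forces $\nabla u=0$ in this rectangle. But the level sets of $u$ are null, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemmas \ref{vanish} and \ref{rigid}, we have $\ell>0$, and $\sigma$ is not constant. Since $\sigma$ is non-negative and largest at $0$, we have $\sigma(0)>0$. The theorem follows from Lemma \ref{expansion} with $\ell_0=\sup\{y<\ell:\sigma(y)>0\}$.
\end{proof}

\section{Approximation within the orbit}

It remains to show that $u$ is a strong limit of elements of $\Os$. It is convenient to label level curves by area. If the distribution of a function $v$ on $D$ has a density $\rho_v$, we put
\[
\hat v(z)=|\{v<v(z)\}|,\qquad\text{so that}\qquad\nabla\hat v=\rho_v(v)\nabla v .
\]
Let $\gamma$ be the inverse function of $\pi-A$. It is $C^1$ on $[0,\pi]$ by \eqref{g}, and $\gamma(\hat v)$ is equimeasurable with $u_0$. The function $w=\hat u$ satisfies $u=\gamma(w)$ and $\rho_w\le1$. It belongs to $H^1_0(D)$, because $\int\rho^2K<\infty$ by Corollary \ref{Plim}.

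\begin{defi}
A \emph{model} is a function $v\in C^\infty(\overline D)$, even in $x$ and $y$, with $v=0$ and $\partial_rv<0$ on $\partial D$, whose only critical points are a non-degenerate saddle at $0$ and two non-degenerate maxima on the $x$-axis.
\end{defi}

\begin{lem}\label{model}
There are models $v_j$ such that $\hat v_j\to w$ uniformly and in $H^1$.
\end{lem}

\begin{proof}
Fix a large $\Lambda$ and $\eps>0$. It suffices to find a model $v$ with
\begin{equation}\label{goal}
\|v-w\|_\infty\le\eps,\qquad E(\hat v)\le(1+C/\Lambda)^2E(w)+\eps,
\end{equation}
where $C$ is an absolute constant. Indeed, then $\|\hat v-w\|_\infty\le2\eps$, and convergence of the energies makes the convergence strong. The parameters $1-\lambda,\tau,\delta,\eta$ below are chosen small, in this order. By the \emph{density} of a function on a set we mean the density of its distribution there.

\textit{Step 1: a radial collar.} Let $\zeta=\Lambda(1-|z|^2)$. Put $w_1(z)=w(z/\lambda)+\Lambda(1-\lambda^2)$ for $|z|\le\lambda$, and $w_1=\zeta$ on the rest of $\mathbb R^2$. The density of $w_1$ is at most $1$. As $\lambda\uparrow1$, we have $w_1\to w$ uniformly in $D$ and $E(w_1)\to E(w)$.

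\textit{Step 2: a steep crest.} Let $\omega_0=w_1(\cdot,0)$ and $\omega_1=w_1(\cdot,2\tau)$. Since $w_1\in H^1_{loc}$, along a sequence $\tau\to0$ we have
\[
\tau\int_{-2}^2|\omega_1'|^2+\frac1\tau\int_{-2}^2(\omega_0-\omega_1)^2\to0 .
\]
For $x\ge0$ put $\bar\omega(x)=\min(\max_{[0,x]}\omega_1,\max_{[x,\infty)}\omega_1)$, and extend it evenly. Then $|\bar\omega'|\le|\omega_1'|$, and $\omega_1\le\bar\omega\le\omega_0$ by Corollary \ref{unif}. Also $\bar\omega=\omega_1$ for $|x|\ge\lambda$. On $[0,\infty)$ the function $\bar\omega$ is first non-decreasing and then non-increasing. So there is a smooth even function $\omega_2$ with these properties:
\begin{itemize}
\item it is within $\tau$ of $\bar\omega+2\Lambda\tau$ in $H^1\cap L^\infty$, and equals it for $|x|\ge\lambda$;
\item its only critical points are a minimum at $0$ and two maxima, all non-degenerate.
\end{itemize}
Let $w_2=w_1$ for $y\ge2\tau$, let $w_2=\omega_2(x)+\Lambda(\tau-y)$ for $y\le\tau$, and interpolate linearly in $y$ in between. The energy of $w_2$ in $(-2,2)\times(0,2\tau)$ tends to $0$, and $w_2\to w_1$ uniformly there. Since $\partial_yw_2\le-\Lambda$ for $y<2\tau$, the density of $w_2$ on $\{|x|<2\}$ is at most $\frac12+4/\Lambda$.

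\textit{Step 3: smoothing the level curves.} The function $w_2$ is non-increasing in $y$ and runs from $+\infty$ to $-\infty$. Let $h(x,t)=\sup\{y:w_2(x,y)>t\}$, and let $h_\delta$ be its convolution with $\varphi_\delta(x)\varphi_\delta(t)$, where $\varphi_\delta$ is an even mollifier. With the notation
\[
\langle F\rangle(x,t)=\int_{\mathbb R^2}\varphi_\delta(x-x')\,\varphi_\delta(t-w_2(z'))\,F(z')\,dz',
\]
we have $\partial_th_\delta=-\langle1\rangle<0$, $\partial_xh_\delta=\langle\partial_xw_2\rangle$ and $\langle\partial_yw_2\rangle=-1$. The equation $h_\delta(x,w_3)=y$ therefore defines a smooth function $w_3$ with $\partial_yw_3<0$. Writing $t=w_3(x,y)$, we have
\begin{equation}\label{avg}
\nabla w_3=\frac{\langle\nabla w_2\rangle}{\langle1\rangle},\qquad dx\,dy=\langle1\rangle\,dx\,dt .
\end{equation}
So the density of $w_3$ on $\{|x|<1\}$ is at most $\frac12+4/\Lambda$. As $\delta\to0$ we have $w_3\to w_2$ locally uniformly, and Jensen's inequality gives
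\[
\limsup_{\delta\to0}\int_{D\cap\{y>0\}}|\nabla w_3|^2\le\int_{\{|x|\le1,\ y\ge0,\ w_2\ge0\}}|\nabla w_2|^2 .
\]
The last region lies in the union of the upper half-disc and the strip of Step 2. For $|y|<\tau/2$ we have $w_3=\omega_2*\varphi_\delta+\Lambda(\tau-y)$.

\textit{Step 4: rounding the crest and restoring the boundary.} Let $\kappa$ be smooth, even and convex, with $\kappa''(0)>0$ and $\kappa(s)=|s|$ for $|s|\ge1$. Then $w_4(x,y)=w_3(x,\eta\kappa(y/\eta))$ has the critical points required of a model.

Let $\varrho$ be the density of $w_4$ on $(-1,1)\times(-\eta,\eta)$. It is the convolution of the densities of two Morse functions of one variable. Both lie in $L^{3/2}$, and the norm of the second tends to $0$ with $\eta$. By Young's inequality, $\varrho\to0$ in $L^3$.

On the annulus $\frac{1+\lambda}2\le r\le1$, the averages in \eqref{avg} involve only nearby points. So there $\partial_rw_4\le-\Lambda$ and $|\nabla w_4|\le C\Lambda$, and $|w_4-\zeta|$ is as small as we wish. Using a radial cut-off, we pass from $w_4$ to $\zeta$ across this annulus while keeping the radial derivative below $-\Lambda/2$. The result is a model $v$. The annulus contributes at most $C\Lambda^2(1-\lambda)$ to its energy, and
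\[
\rho_v\le1+C/\Lambda+\varrho .
\]
Finally, $\nabla v$ is bounded independently of $\eta$, and $\int_D\varrho(v)^2=\int\varrho^2\rho_v\to0$ as $\eta\to0$. This proves \eqref{goal}.
\end{proof}

We finish with Moser's method \cite{Mos} and action-angle coordinates, as in the classification of Morse functions under area-preserving maps \cite{DMT}.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $v=v_j$ be one of the models in Lemma \ref{model}. An increasing reparametrisation of its values does not change $\hat v$, so we may assume that its critical values are $c$ and $m$. Then $v=u_0\circ\Phi$ for an orientation-preserving diffeomorphism $\Phi$ that commutes with the reflection in $I$. To construct $\Phi$, match symmetric Morse charts at the critical points, extend along the figure eight $\{v=c\}$, and then extend over the three remaining annuli, on which both functions are circle fibrations. Let
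\[
\Sigma=\partial D\cup\{v=c\}\cup\{v=m\}.
\]
The changes in Steps 1 and 2 respect the reflection.

\textit{Step 1: we may assume that $\Phi$ preserves area near $\Sigma$.} Let $\mathcal J=\det D\Phi$. Suppose that a smooth field $Y$ vanishes on a compact set $F\subset\Sigma$, and that $\dv Y=\mathcal J-1$ near $F$. Cut $Y$ off at distance $\eta$ from $F$, and let $\Psi$ be the time-one map of the field $-Y/(1+s(\mathcal J-1))$, $0\le s\le1$. Then $\Phi\circ\Psi$ preserves area near $F$.

The maps $\Psi$ are bi-Lipschitz uniformly in $\eta$, and they equal the identity outside the $\eta$-neighbourhood of $F$. So $\widehat{v\circ\Psi}=\hat v$ except where $v$ is within $C\eta$ of $\{0,c,m\}$. Moreover $|\nabla\widehat{v\circ\Psi}|\le C\rho(v\circ\Psi)$. By \eqref{g}, $\widehat{v\circ\Psi}\to\hat v$ uniformly and in $H^1$ as $\eta\to0$.

We apply this twice. First, $F$ is the set of critical points. After that $\mathcal J=1$ near these points, and we take $F=\Sigma$, obtaining $Y$ by integration along the normals to the curves in $\Sigma$.

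\textit{Step 2: we may assume that $|\{v>c\}|=A(c)$.} Fix smooth bump functions $\varphi_1,\varphi_2$ of integral one, supported in $D^+\cap\{c<u<m\}$ and in $D^+\cap\{0<u<c\}$ respectively. Take $X\in C_c^\infty(D^+;\mathbb R^2)$ with $\dv X=\varphi_1-\varphi_2$, extend it by reflection, and let $T_s$ be its flow.

Since $\hat v_j\to w$ uniformly, the sets $\Sigma$ stay at a fixed distance from the supports of the bumps. So for $|s|\le s_1$, with $s_1$ independent of $j$, the map $T_s$ preserves area near $\Sigma$ and changes the area of $\{v_j>c\}$ by exactly $2s$. Also $|\{v_j>c\}|=\pi-\hat v_j(0)\to A(c)$. Hence $v_j\circ T_{s_j}^{-1}$ has the required property for some $s_j\to0$. This replacement changes $E(\hat v_j)$ by a factor $1+O(s_j)$, so we still have $\hat v_j\to w$ uniformly and in $H^1$.

\textit{Step 3: conclusion.} Now $|\{v>t\}|=A(t)$ for $t$ near $0$, $c$ and $m$. So $\tilde v=\gamma(\hat v)$ is smooth, has the same critical points as $v$, and equals $u_0\circ\Phi$ near $\Sigma$.

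On each of the three annuli we use coordinates $(t,\tau)$, where $t$ is the value of the function and $\tau$ is the time along its Hamiltonian flow. The area element is $dt\,d\tau$. For both $\tilde v$ and $u_0$, the period is $\rho(t)$ on the outer annulus and $\rho(t)/2$ on the two inner ones. Near the ends of each annulus, $\Phi$ has the form $(t,\tau)\mapsto(t,\tau+\lambda(t))$. Extending $\lambda$ smoothly across each annulus gives an area-preserving diffeomorphism $\phi$ with $\tilde v=u_0\circ\phi$.

Thus $\gamma(\hat v_j)\in\Os$. Since $\gamma$ is $C^1$, these functions converge to $\gamma(w)=u$ uniformly and in $H^1$. Together with Lemma \ref{lower} and \eqref{conv}, this gives $E(u)=\inf_{\Os}E$.
\end{proof}

\begin{rem}
The field $\nabla^\perp u$ is a weak steady Euler flow in the whole disc. That is, $\int_D\nabla u\cdot DX\,\nabla u=0$ for every divergence-free $X\in C_c^\infty(D;\mathbb R^2)$. If $X$ is symmetric under the reflection in $I$, this holds because its flow preserves $\mathcal A$. If $X$ is antisymmetric, it holds by parity. So the strong closure of every twin peak orbit contains a steady flow with a vortex sheet.
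\end{rem}

\end{document}
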